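\documentclass[12pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\eps{\varepsilon}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cE{\mathcal E}
\newcommand\cT{\mathcal T}
\newcommand\cR{\mathcal R}
\newcommand\dist{\operatorname{dist}}
\newcommand\diag{\operatorname{diag}}
\newcommand\Id{{\rm Id}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Conditional stability of viscous shocks\\ without localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a spectrally nondegenerate viscous shock with $p$ unstable
eigenvalues is asymptotically orbitally stable in $H^s$ on the whole of its
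local center stable manifold, with no $L^1$ assumption on the perturbation.
The manifold is therefore unique, and is the stable manifold of the family of
translates. The result holds for Lax and undercompressive shocks of any
amplitude, for parabolic systems and for symmetrizable hyperbolic--parabolic
systems such as compressible Navier--Stokes. For $p=0$ it says that Evans
stability implies nonlinear stability in $H^s$. The integrability exponent $2$
is optimal: for every $q>2$ we give an Evans-stable shock that is unstable
under smooth perturbations small in $L^q\cap L^\infty$.
\end{abstract}

\tableofcontents

\section{Introduction}

Zumbrun \cite{Z1,Z2,Z3} has shown that a viscous shock with $p$ unstable
eigenvalues has a center stable manifold of codimension $p$, and is orbitally
stable under localized perturbations on this manifold; the weakest
localization allowed is smallness in $L^1\cap H^s$. The manifold itself lies
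in an $L^2$-based Sobolev space and is built by a truncation, on which it might
depend. Its non-integrable points are not covered by these theorems. In this
paper we show that they too are attracted to the shock, and that in general
no integrability weaker than $L^2$ suffices.

Consider a nonconstant standing wave $\bar u(x)$, $\bar u(\pm\infty)=u_\pm$, of
\begin{equation}\label{cons}
u_t+f(u)_x=(B(u)u_x)_x,\qquad x\in\R,\quad u\in\R^n .
\end{equation}
Set $A_\pm=df(u_\pm)$, $B_\pm=B(u_\pm)$, fix an integer $s\ge3$, and assume:

\medbreak
(H0) $f,B\in C^{s+1}$, and for some $\theta>0$,
$|\partial_x^j(\bar u-u_\pm)|\le Ce^{-3\theta|x|}$ on $\pm x\ge0$, $0\le j\le s+1$.

(H1) The eigenvalues of $A_\pm$ are real, simple and nonzero.

(H2) For real $\xi$, the eigenvalues of $i\xi A_\pm+\xi^2B_\pm$ have real part
at least $c\xi^2/(1+\xi^2)$, $c>0$.

(H3) Near the closure of the profile there are $C^{s+1}$ coordinates
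$W=(W_1,W_2)$, with $W_1$ possibly absent, in which \eqref{cons} reads
\[
W_t+\tilde A(W)W_x=\tilde B(W)W_{xx}+g(W)(W_x,W_x),\qquad
\tilde B=\diag(0,b),\quad g=(0,g_2).
\]
The coefficients are $C^s$, and $\tilde A_{11},\tilde A_{12}$ are $C^{s+1}$.
There is a $C^1$ symmetric positive definite matrix $S(W)=\diag(S_1,S_2)$ such
that $S_2b$ has positive definite symmetric part, $S_1\tilde A_{11}$ is
symmetric and definite (of either sign), and
$S_1\tilde A_{12}=(S_2\tilde A_{21})^T$ at $W(u_\pm)$.
\medbreak

For $B=\Id$ and $s=3$ these follow from the hypotheses of \cite{Z1}.
Condition (H3) holds for every strictly parabolic system, by Lyapunov's lemma.
It also holds for noncharacteristic shocks of compressible Navier--Stokes and
MHD, in Eulerian or Lagrangian coordinates, where (H2) amounts to the genuine
coupling condition \cite{Ka,SK,MaZ2}.

The linearized operator is
\[
Lv=(B(\bar u)v_x)_x-(Av)_x,\qquad Av:=df(\bar u)v-(dB(\bar u)v)\bar u_x ,
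\]
and $L\bar u_x=0$. Let $p<\infty$ be the number of eigenvalues of $L$ in
$\Re\lambda>0$, with multiplicity. Let $\Pi_u$ be their total eigenprojection,
with range $\Sigma_u$ and kernel $\Sigma_{cs}$, and let $\Pi_1$ be the
$L^2$-orthogonal projection onto $\bar u_x^\perp$. Let $P_\pm$ be the
eigenprojection of $A_\pm$ onto the \emph{incoming} modes: those with negative
eigenvalue for $A_+$, and with positive eigenvalue for $A_-$.
Our spectral assumptions are:

\medbreak
(D1) No point of $i\R\setminus\{0\}$ is an $L^2$ eigenvalue of $L$.

(D2) If $Lw+\beta\bar u_x=0$, where $\beta\in\C$, $w_x\in H^1$, and $w$ has
limits $w_\pm$ with $P_\pm w_\pm=0$, then $\beta=0$ and $w$ is a multiple of $\bar u_x$.
\medbreak

For a Lax shock, (D2) follows from the transversality and Liu--Majda
conditions assumed in \cite{Z1,Z3}. For a shock of any type, it holds if the
Evans function has a simple zero at the origin. See Lemma \ref{l:evans}.

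Let $\cT$ be the set of translates of $\bar u$, and
$\dist(u)=\inf_a\|u(\cdot+a)-\bar u\|_{H^s}$. By a \emph{center stable
manifold} we mean any translation-invariant subset of $\bar u+H^s$ that is
invariant in forward time as long as the solution stays in a fixed neighborhood
of $\cT$, contains all solutions that stay sufficiently near $\cT$ for $t\ge0$,
and on which $\|\Pi_u(u-\bar u)\|_{H^s}=o(\|u-\bar u\|_{H^s})$ as $u\to\bar u$.
The manifolds of \cite{Z1,Z3}, intersected with $\bar u+H^s$, are examples.

\begin{theorem}\label{t:main}
Assume (H0)--(H3) and (D1)--(D2). There are $\delta_0,\eps_0,C>0$ with the
following properties. Call a solution \emph{trapped} if it exists and satisfies
$\dist(u(t))\le\delta_0$ for all $t\ge0$, and let $\cM$ be the set of data with
$\dist(u_0)<\eps_0$ whose solutions are trapped.

(i) For $u_0\in\cM$ there is $\alpha\in C^1$ such that
$v(x,t)=u(x+\alpha(t),t)-\bar u(x)$ satisfies
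\begin{gather}
\sup_{t\ge0}\|v(t)\|_{H^s}^2+\int_0^\infty
\big(\|v_x\|_{H^{s-1}}^2+|\dot\alpha|^2\big)\,dt\le C\dist(u_0)^2,\label{bound}\\
\|v(t)\|_{H^s}+|\dot\alpha(t)|\to0\quad\text{as }t\to\infty.\label{conv}
\end{gather}

(ii) There is a Lipschitz map $\Phi$ from an $H^s$ ball about $0$ in
$\Sigma_{cs}\cap\bar u_x^\perp$ to the $p$-dimensional space $\Sigma_u$, with
$|\Phi(w)|\le C\|w\|_{H^s}^2$, such that within $\{\dist<\eps_0\}$ the set $\cM$
consists exactly of the translates of the functions $\bar u+w+\Pi_1\Phi(w)$.

(iii) Every center stable manifold coincides with $\cM$ near $\cT$.

In particular, if $p=0$, then \eqref{bound}--\eqref{conv} hold for all data
with $\dist(u_0)<\eps_0$.
\end{theorem}

In the semilinear case, smoothing lowers the regularity required.

\begin{corollary}\label{c:semi}
Under the hypotheses of \cite[Theorem 1.2]{Z1}, the $H^2$ center stable
manifold constructed there is unique near $\cT$. A solution starting on it at
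small $H^2$ distance $E$ from $\cT$ stays within $H^2$ distance $CE$ of $\cT$,
and this distance tends to zero. If $p=0$, the same conclusion holds for all
small perturbations with $L^2\cap L^\infty$ in place of $H^2$.
\end{corollary}

For $p=0$, therefore, perturbations small in $L^q\cap L^\infty$ with
$1\le q\le2$ stay uniformly small modulo translation. This range of $q$ is exact.

\begin{theorem}\label{t:sharp}
Let $2<q\le\infty$. There is a system with $B=\Id$ and polynomial $f$, having a
Lax shock that satisfies the hypotheses of \cite[Theorem 1.2]{Z1} with $p=0$,
for which the following holds. There are $C_c^\infty$ perturbations tending to
zero in $W^{r,q}\cap W^{r,\infty}$ for every $r$, whose solutions are global and satisfy
\[
\sup_{t\ge0}\ \inf_a\|u(\cdot+a,t)-\bar u\|_{L^\infty}\to\infty .
\]
\end{theorem}

\subsection{Discussion and open problems}

The passage from spectral to nonlinear stability for general systems is due to
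Zumbrun and Howard \cite{ZH} and Mascia and Zumbrun \cite{MaZ1,MaZ2}.
Yang and Zumbrun \cite{YZ} recently reached $L^1\cap H^4$ data for
undercompressive shocks. These works, like \cite{Z1,Z2,Z3}, close an iteration
using the time decay produced by localized data. Stability without $L^1$ is
known by the method of $a$-contraction, which uses a convex entropy; see Kang,
Vasseur and Wang \cite{KVW} for weak Navier--Stokes shocks, and Kwon, Meng and
Vasseur \cite{KMV} for weak extremal shocks of general systems.
Theorem \ref{t:main} restricts neither the amplitude nor the characteristic
family, and uses no entropy. To our knowledge it is new even for $p=0$.
Part (ii) also supplies the invariant manifold without the assumption of
\cite{Z3} that the hyperbolic equations be linear; the removal of that
assumption is posed as a question in \cite[\S1.1]{Z3}.

The proof uses neither Green function bounds nor decay rates. Away from the
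shock, different characteristic families are decoupled by a quartic interaction
potential of Glimm--Bony type \cite{Gl,Bo}. This potential, with the
accompanying splitting of the nonlinearity, was used by He, Huang, Liu and Xu
\cite{HHLX} for weak rarefaction waves with $B=\Id$. For a large shock the main
difficulty is in the layer, where the energy identity has no sign. We show
that the incoming flux far from the layer is small compared with the total
dissipation, and that this flux controls the layer, up to a term at the final
time. The second step is a limiting absorption estimate, proved by the
compactness argument familiar from scattering theory \cite{Ag}; for earlier
$L^2$-in-time estimates on shocks see \cite{KK,GMWZ}. The outcome is a
differential inequality, \eqref{key2}, which forces the time-integrated local
energy either to stay of the size of the data or to grow exponentially.

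Theorem \ref{t:sharp} comes from three-wave resonance, as studied for inviscid
systems in \cite{MR,JMR}. Heuristically, a wave train of amplitude $\epsilon$
and wave number $k$ lives for a time $k^{-2}$, during which a resonant
interaction multiplies amplitudes by $\epsilon/k$. This factor is the $L^2$
norm of a train of length $k^{-2}$.

Several questions remain. There is in general no uniform rate in \eqref{conv},
since one component of the example in Section \ref{s:sharp} solves a convected
heat equation. A rate in $L^\infty$ is plausible, but we do not prove one, and
we do not reprove the rates of \cite{Z1,Z3} for data small in $L^1$.
Families of overcompressive profiles violate (D2) and are not treated.
Theorem \ref{t:sharp} concerns the general class, and does not decide whether
$q>2$ is admissible for a particular system such as gas dynamics.

\medskip
{\bf Plan of the paper.}
Section \ref{s:red} contains the perturbation equations and a damping estimate.
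Section \ref{s:far} treats the far field and Section \ref{s:layer} the shock
layer. Theorem \ref{t:main} and Corollary \ref{c:semi} are proved in Section
\ref{s:cond}, and Theorem \ref{t:sharp} in Section \ref{s:sharp}. Two auxiliary
lemmas are proved in the appendix.

\section{Reduced equations and preliminary estimates}\label{s:red}

We use two standard facts; see \cite{Ka,MaZ1,Z4} and \cite[\S2]{Z3}.

\medbreak
(F1) If $\dist(u_0)$ is small, \eqref{cons} has a unique solution on $[0,1]$
with $u-\bar u\in C^0H^s\cap C^1H^{s-2}$ and $\partial_xW_2\in L^2H^s$. It
satisfies $\dist(u(t))\le C\dist(u_0)$ and depends continuously in $C^0L^2$ on
the data. Energy estimates at this regularity are justified by Friedrichs
mollifiers.

(F2) $L$ generates a $C^0$ semigroup on $L^2$ and on $H^s$. On either space its
spectrum in $\Re\lambda>0$ consists of the same $p$ eigenvalues, and
$\Pi_u:L^2\to H^s$ is bounded.
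\medbreak

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner
product of $L^2(\R)$, and put $\omega(x)=1/\cosh\theta x$.

\subsection{Reduced equations}

If $\dist(u)$ is small, the implicit function theorem gives a unique shift
$\alpha$ for which $v=u(\cdot+\alpha)-\bar u$ is small and orthogonal to
$\bar u_x$, and then $\dist(u)\le\|v\|_{H^s}\le C\dist(u)$. This is the phase
condition of \cite[\S3.1]{Z1}. Along a solution, $\alpha$ is $C^1$ and
\begin{equation}\label{pert}
v_t=Lv+\dot\alpha\bar u_x+\cN,\qquad \cN=N(v)_x+\dot\alpha v_x,\qquad
\dot\alpha=-\frac{\langle\bar u_x,Lv+N(v)_x\rangle}{\langle\bar u_x,\bar u_x+v_x\rangle},
\end{equation}
where $N(v)=O(|v|^2+|v||v_x|)$ is the Taylor remainder of $B(u)u_x-f(u)$.

Until the end of Section \ref{s:layer} we consider a solution with
\begin{equation}\label{small}
\|v(t)\|_{H^s}\le\delta\quad\text{for }0\le t\le T,
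\end{equation}
where $\delta$ is sufficiently small. Thus $|\partial_x^kv|\le C\delta$ for
$k\le s-1$. Constants are independent of $T$ and $\delta$, and their dependence
on other parameters is shown by subscripts. Define $E_0=\|v(0)\|_{H^s}$ and
\[
Z(T)=\int_0^T\|\omega v\|^2dt,\qquad
X^2=Z(T)+\int_0^T\|v_x\|_{H^{s-1}}^2dt .
\]
Integrating by parts in the formula for $\dot\alpha$, and using (H0), we have
\begin{equation}\label{basic}
|\dot\alpha|\le C\|\omega v\|,\qquad
\|\cN\|\le C\|v\|_{H^s}\big(\|\omega v\|+\|v_x\|_{H^1}\big),\qquad
\int_0^T\|v_t\|^2dt\le CX^2 .
\end{equation}
If $(v^*,\alpha^*)$ is a second solution satisfying \eqref{small}, then likewise
\begin{equation}\label{basicdiff}
|\dot\alpha-\dot\alpha^*|\le C\|v-v^*\|_{H^1},\qquad
\|\cN-\cN^*\|\le C\delta\|v-v^*\|_{H^2}.
\end{equation}

\subsection{Nonlinear damping estimate}

We need a version of the damping estimate of \cite{MaZ2,Z4} in which
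$\int\|v\|^2dt$, which may grow almost linearly in $T$, does not appear.
Write $W=W(\bar u+v)$.

\begin{lemma}\label{l:damp}
Let $q=(q_1,q_2)$ solve $q_t+(\tilde A(W)-\dot\alpha)q_x-\tilde B(W)q_{xx}=r$, where
\[
|q|\le\Lambda,\qquad |r|+|\partial_xr_1|\le C(\omega+\delta)|q_x|+\Lambda
\]
for some function $\Lambda(x,t)$. Then there is a functional $\cE(t)$, uniformly
equivalent to $\|q(t)\|_{H^1}^2$, with $\dot\cE+c\|q_x\|^2\le C\|\Lambda\|^2$.
\end{lemma}

\begin{proof}
See Appendix \ref{s:app}.
\end{proof}

\begin{proposition}\label{p:damp}
Under \eqref{small},
\begin{equation}\label{damp}
X^2\le C\Big(E_0^2+Z(T)+\int_0^T\|v_x\|^2dt\Big),\qquad
\|v(T)\|_{H^s}^2\le C\big(E_0^2+X^2+\|v(T)\|^2\big).
\end{equation}
If $v,v^*$ satisfy \eqref{small} for all $T$, then for $d=v-v^*$ and $\gamma>0$,
\begin{equation}\label{dampdiff}
\int_0^\infty e^{-2\gamma t}\|d\|_{H^2}^2dt\le
C\|d(0)\|_{H^2}^2+C\int_0^\infty e^{-2\gamma t}\|d\|^2dt .
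\end{equation}
\end{proposition}

\begin{proof}
Let $V=W-W^*$, and let brackets denote the difference of a quantity between the
two solutions. Then
\[
V_t+(\tilde A(W)-\dot\alpha)V_x-\tilde B(W)V_{xx}
=([\dot\alpha]-[\tilde A])W^*_x+[\tilde B]W^*_{xx}+[g(W)(W_x,W_x)].
\]
The terms containing $\tilde B$ or $g$ have zero first component.

Take first $v^*=0$ and $q=\partial_x^{s-1}V$. In $r$ and $\partial_xr_1$ the
highest derivative is $\partial_x^sV=q_x$, and its coefficient is
$O(|W_x|+|W^*_x|)=O(\omega+\delta)$. All lower derivatives of $V$ are bounded,
so Leibniz' rule shows that Lemma \ref{l:damp} applies with
\[
\Lambda=C\Big(\omega|V|+\omega|\dot\alpha|+\sum_{k=1}^{s-1}|\partial_x^kV|\Big).
\]
By interpolation,
$\|\Lambda\|\le\eps\|\partial_x^sV\|+C_\eps(\|V_x\|+\|\omega V\|)$.
For $0\le k\le s-1$, the quantities $\|\omega V\|+\|V_x\|_{H^k}$ and
$\|\omega v\|+\|v_x\|_{H^k}$ are equivalent, as are $|V|$ and $|v|$.
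Integration in time gives \eqref{damp}.

For general $v^*$ take $q=V_x$. The lemma now applies with
\[
\Lambda=C(|V|+|V_x|)+C\big(|V|+|[\dot\alpha]|\big)\sum_{k=1}^3|\partial_x^kW^*|,
\]
and $\|\Lambda\|\le C\|d\|_{H^1}$ by \eqref{basicdiff}. Interpolation gives
$\dot\cE+c\|d\|_{H^2}^2\le C\|d\|^2$, and \eqref{dampdiff} follows.
\end{proof}

\section{Far-field estimates}\label{s:far}

We work on $x\ge0$; the side $x\le0$ follows by reflection. Choose linear
coordinates in which $A_+=\diag(a_1,\dots,a_n)$, $a_1<\dots<a_n$, with basis
$e_1,\dots,e_n$. Unless indicated otherwise, $L^r_{t,x}$ norms are over
$(0,T)\times(0,\infty)$. Fix a smooth nondecreasing $\chi$, equal to $0$ on
$(-\infty,1]$ and $1$ on $[2,\infty)$, and put $\chi_R(x)=\chi(x/R)$ for $R\ge1$.

\subsection{Normal form}

With $Q(v)=f(u_++v)-f(u_+)-A_+v$ and $G^0=(B(u_++v)-B_+)v_x$, equation
\eqref{pert} reads
\begin{equation}\label{far}
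v_t+(A_+-\dot\alpha)v_x+Q(v)_x-B_+v_{xx}=G^0_x+H^0,
\end{equation}
where, by (H0),
$|H^0|+|H^0_x|\le C\omega^3(|\dot\alpha|+\sum_{k=0}^3|\partial_x^kv|)$.

The eigenvalues in (H2) are $i\xi a_j+\xi^2\nu_j+O(\xi^3)$ with
$\nu_j=(B_+)_{jj}$, so $\nu_j>0$. Let $D=\diag(\nu_j)$, and define $M$ by
$M_{jj}=0$ and $M_{ij}=(B_+)_{ij}/(a_j-a_i)$, so that $B_++A_+M-MA_+=D$.
Applying $\Id+M\partial_x$ to \eqref{far}, we find that $z=v+Mv_x$ solves
\[
z_t+(A_+-\dot\alpha)z_x+Q(z)_x-Dz_{xx}=G_x+H,
\]
where $H=H^0+MH^0_x$ and
\[
G=(MB_+-DM)v_{xx}+Q(z)-Q(v)-MQ(v)_x+G^0+MG^0_x=O(|v_{xx}|+\delta|v_x|).
\]

Split $Q(z)=\sum_kQ(z_ke_k)+Q^\times(z)$. Since $Q$ is $C^2$ with $Q(0)=0$ and $dQ(0)=0$,
\[
|Q^\times(z)|\le C\mu,\qquad |z_j\,\partial_xQ(z_ke_k)|\le C\mu|z_x|\quad(k\ne j),
\qquad\text{where }\mu:=\sum_{k<l}|z_kz_l| .
\]
Let $\eta\in C^2(\R)$ satisfy $\eta(0)=\eta'(0)=0$ and $0\le\eta''\le1$.
Multiplying the $j$th equation by $\eta'(z_j)$ gives the balance law
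\begin{equation}\label{law}
\partial_t\eta(z_j)+\partial_xF_j+\nu_j\eta''(z_j)z_{j,x}^2=\sigma_j,
\end{equation}
where, with $h_j=Q_j^\times-G_j-\nu_jz_{j,x}$,
\begin{align*}
F_j&=(a_j-\dot\alpha)\eta(z_j)+\int_0^{z_j}\eta'(y)\,\partial_jQ_j(ye_j)\,dy+\eta'(z_j)h_j,\\
\sigma_j&=\eta''(z_j)z_{j,x}(Q_j^\times-G_j)
-\eta'(z_j)\sum_{k\ne j}\partial_xQ_j(z_ke_k)+\eta'(z_j)H_j .
\end{align*}
Uniformly in $\eta$,
\begin{equation}\label{sigma}
|\sigma_j|\le C|z_x|\big(\mu+|v_{xx}|+\delta|v_x|\big)+|z||H|,\qquad
|F_j|\le C\sum_{k=0}^2|\partial_x^kv|^2 .
\end{equation}
Set $J=\|\mu\|_{L^2_{t,x}}$. By Cauchy--Schwarz, and Sobolev embedding near $x=0$,
\begin{equation}\label{totals}
\|h\|_{L^2_{t,x}}\le C(X+J),\qquad \|\sigma_j\|_{L^1_{t,x}}\le CX(X+J),\qquad
\int_0^T|F_j(0,t)|\,dt\le CX^2 .
\end{equation}
In the rest of this section $\eta(y)=y^2/2$. We then write $\rho_j=z_j^2/2$, and have
\begin{equation}\label{flux}
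F_j=(a_j+O(\delta))\rho_j+z_jh_j .
\end{equation}

\subsection{Interaction estimate}

The following is the counterpart of \cite[Lemma 5.1]{HHLX}.

\begin{lemma}\label{l:inter}
$J\le C\delta(E_0+X)$, and $\|v(T)\|\le C(E_0+X)$.
\end{lemma}

\begin{proof}
For $i<j$ let $\mathcal P(t)=\iint_{0<x<y}\rho_j(x)\rho_i(y)\,dx\,dy$.
By \eqref{law} and $\|\rho_k\|_{L^1}\le C\delta^2$,
\[
\dot{\mathcal P}+\int_0^\infty(F_j\rho_i-F_i\rho_j)\,dx\le
C\delta^2\Big(|F_j(0,t)|+\int_0^\infty\big(|\sigma_i|+|\sigma_j|\big)\,dx\Big);
\]
the dissipative terms have a favorable sign and have been dropped. By
\eqref{flux} and $a_j>a_i$, the integrand on the left is at least
$cz_i^2z_j^2-C\delta\mu|h|$. Integrating in time, summing over $i<j$, and using
\eqref{totals}, we obtain
\[
J^2\le C\delta^2(E_0^2+X^2+XJ)+C\delta J(X+J).
\]
This gives the first bound. Integration of \eqref{law} over
$(0,T)\times(0,\infty)$ then bounds $\|z(T)\|_{L^2(0,\infty)}$ by $C(E_0+X)$.
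Finally $v=z-Mv_x$, and
$\|v_x(T)\|^2\le E_0^2+2\int_0^T\|v_{xx}\|\|v_t\|\,dt\le E_0^2+CX^2$.
\end{proof}

\subsection{Incoming flux and dissipation}

The term $v_{xx}$ in \eqref{sigma} is linear. It is nevertheless small far from
the shock, because only long waves travel that far.

\begin{lemma}\label{l:vxx}
For each $\eps\in(0,1)$, if $R\ge R_\eps$ and $\delta\le\delta_\eps$, then
\[
\|v_{xx}\|_{L^2((0,T)\times(R,\infty))}\le\eps X+C_\eps E_0 .
\]
\end{lemma}

\begin{proof}
Let $q=\chi_{R/2}v_x$, a function on the whole line. By \eqref{far},
$q_t+A_+q_x-B_+q_{xx}=r$, where
\[
r=\chi_{R/2}\,\partial_x\big(\dot\alpha v_x-Q(v)_x+G^0_x+H^0\big)
+O\big(R^{-1}(|v_x|+|v_{xx}|)\big).
\]
Thus $\|r\|_{L^2_{t,x}}\le C(\delta+R^{-1})X$. Take the Fourier transform in
$x$. On $\eps\le|\xi|\le1/\eps$, (H2) gives
$|e^{-t(i\xi A_++\xi^2B_+)}|\le C_\eps e^{-c_\eps t}$, so these frequencies
contribute at most $C_\eps(E_0+\|r\|_{L^2_{t,x}})$ to the space-time $L^2$ norm
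of $q_x$. At all other frequencies $|\xi|\le\eps(1+\xi^2)$, so they contribute
at most $C\eps\|q\|_{L^2_tH^2_x}\le C\eps X$. Since $q_x=v_{xx}$ on $x\ge R$,
the result follows after renaming $\eps$.
\end{proof}

We measure the incoming part of a function $w$ at distance $R$ by
\[
I_R(w)^2=\int_0^\infty\chi_R'(x)\big(|P_+w(x)|^2+|P_-w(-x)|^2\big)\,dx .
\]
Note that $\chi_R'$ is a probability density supported in $[R,2R]$.

\begin{proposition}\label{p:far}
For each $\eps>0$, if $R\ge R_\eps$ and $\delta\le\delta_\eps$, then
\begin{align}
\int_0^TI_R(v)^2dt&\le\eps X^2+C_\eps E_0^2,\label{in}\\
\int_0^T\!\!\int_{|x|\ge2R}|v_x|^2&\le\eps X^2+C_\eps E_0^2
+C\int_0^T\!\!\int_{|x|\le2R}|v|^2.\label{diss}
\end{align}
\end{proposition}

\begin{proof}
Collect the error terms in
\[
\Theta=E_0^2+\iint\chi_R\big(|\sigma|+|v_{xx}|^2\big)+\iint\chi_R'\big(|h|^2+|v_x|^2\big).
\]
We have $\iint\chi_R|z||H|\le C\omega(R)X^2$ and $\chi_R'\le C/R$. Hence
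\eqref{sigma}, \eqref{totals} and Lemmas \ref{l:inter} and \ref{l:vxx} give
$\Theta\le\eps X^2+C_\eps E_0^2$ for $R$ large and $\delta$ small.
Integrating \eqref{law} against $\chi_R$,
\[
\nu_j\iint\chi_Rz_{j,x}^2-\iint\chi_R'F_j\le C\Theta .
\]
If $a_j<0$, then \eqref{flux} gives $-F_j\ge cv_j^2-C(|h|^2+|v_x|^2)$, which
proves \eqref{in}. For every $j$ we have $F_j\le C(|v|^2+|v_x|^2+|h|^2)$.
Summing over $j$ and using $v_x=z_x-Mv_{xx}$ proves \eqref{diss}.
\end{proof}

\section{Estimates in the shock layer}\label{s:layer}

\subsection{Linear estimate}

The next lemma is the only place where (D1)--(D2) are used. It is essential
that $C_0$ does not depend on $R$ or $\eps$.

\begin{lemma}\label{l:lap}
There are $C_0,R_0$ such that for all $R\ge R_0$ and $\eps>0$,
\[
\|\omega w\|\le C_0I_R(w)+\eps\big(\|w_x\|_{H^1}+|\beta|\big)
+\frac{C_{\eps,R}}{1+|\tau|}\big\|\omega\big((i\tau-L)w-\beta\bar u_x\big)\big\|
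\]
for all $\tau\in\R$, $\beta\in\C$, and $w\in H^2$ orthogonal to $\bar u_x$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the space of pairs $(w,\beta)$ with $w_x\in H^1$,
$\langle\bar u_x,w\rangle=0$ and $Lw+\beta\bar u_x=0$. For such a pair,
$B(\bar u)w_x-Aw+\beta\bar u$ is constant. As $w_x\to0$ and $A_\pm$ are
invertible, $w$ has limits $w_\pm$. By (D2), the map
$(w,\beta)\mapsto(P_+w_+,P_-w_-)$ is injective on $\mathcal K$. So $\mathcal K$
is finite-dimensional, and on it the quadratic forms $I_R^2$ converge as
$R\to\infty$ to the positive definite form $|P_+w_+|^2+|P_-w_-|^2$.
We may therefore choose $C_0,R_0$ with
\begin{equation}\label{zero}
\|\omega w\|\le\tfrac12C_0I_R(w)\qquad\text{for }(w,\beta)\in\mathcal K,\ R\ge R_0 .
\end{equation}

Suppose the lemma fails for some $R\ge R_0$ and $\eps>0$. Then there are
$w_m,\beta_m,\tau_m$ with $\langle\bar u_x,w_m\rangle=0$,
\[
\|\omega w_m\|=1,\qquad C_0I_R(w_m)\le1,\qquad
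\|\partial_xw_m\|_{H^1}+|\beta_m|\le1/\eps,
\]
and $\|\omega((i\tau_m-L)w_m-\beta_m\bar u_x)\|=o(1+|\tau_m|)$. Since
\begin{equation}\label{Lw}
\|Lw\|\le C(\|\omega w\|+\|w_x\|_{H^1}),
\end{equation}
the $\tau_m$ are bounded. Also $|w_m(x)|\le C_\eps(1+|x|)^{1/2}$. Along a
subsequence, $\tau_m\to\tau$, $\beta_m\to\beta$, $w_m\to w$ locally uniformly,
and $\partial_xw_m\rightharpoonup w_x$ in $H^1$. By dominated convergence,
\[
\|\omega w\|=1,\qquad C_0I_R(w)\le1,\qquad\langle\bar u_x,w\rangle=0,
\qquad (i\tau-L)w=\beta\bar u_x .
\]
If $\tau=0$, this contradicts \eqref{zero}. If $\tau\ne0$, the equation and
\eqref{Lw} show that $w\in H^2$. Then $w-\beta\bar u_x/(i\tau)$ lies in the
kernel of $i\tau-L$, and vanishes by (D1). Orthogonality gives $w=0$, again a
contradiction.
\end{proof}

\subsection{A differential inequality for the local energy}

\begin{proposition}\label{p:key}
There is $C_*$ such that, under \eqref{small},
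\begin{align}
\|v(T)\|_{H^s}^2+X^2&\le C_*\big(E_0^2+Z(T)\big),\label{key1}\\
Z(T)&\le C_*\big(E_0^2+Z'(T)\big).\label{key2}
\end{align}
Estimate \eqref{key1} also holds for $v=e^{tL}v_0$, for every $v_0\in H^s$.
\end{proposition}

\begin{proof}
Insert \eqref{diss} in the first estimate of \eqref{damp}, with $\eps$ small
enough that the term $\eps X^2$ can be absorbed. For a fixed $R$ this gives
\[
X^2\le C\Big(E_0^2+Z(T)+\int_0^T\!\!\int_{|x|\le2R}(|v|^2+|v_x|^2)\Big).
\]
By interpolation on $[-2R,2R]$, the inner integral is at most
$\eps'\|v_{xx}\|^2+C_{\eps',R}\|\omega v\|^2$ for any $\eps'>0$. Hence
$X^2\le C(E_0^2+Z(T))$. The second estimate of \eqref{damp} and Lemma
\ref{l:inter} now give \eqref{key1}.

So far, orthogonality has served only to bound $\dot\alpha$, and smallness only
to bound nonlinear terms. The same proof therefore applies to $v_t=Lv$, with
$\dot\alpha$, $Q$, $G^0$, $\mu$ and $\delta$ replaced by zero, $V$ by
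$dW(\bar u)v$, and the coefficients in Lemma \ref{l:damp} evaluated on the profile.

For \eqref{key2}, let $\hat v(\tau)=\int_0^Te^{-i\tau t}v\,dt$, and define
$\hat\cN$ and $\beta=\widehat{\dot\alpha}$ in the same way. By \eqref{pert},
\[
(i\tau-L)\hat v-\beta\bar u_x=\hat\cN+v(0)-e^{-i\tau T}v(T).
\]
Apply Lemma \ref{l:lap}, square, and integrate in $\tau$. Since
$(1+|\tau|)^{-2}$ is integrable, Plancherel's theorem and \eqref{basic} yield
\[
Z(T)\le C\int_0^TI_R(v)^2dt+C\eps^2X^2
+C_{\eps,R}\big(\delta^2X^2+E_0^2+\|\omega v(T)\|^2\big).
\]
By \eqref{in} and \eqref{key1}, the right side is at most
$(C\eps+C_{\eps,R}\delta^2)Z(T)+C_{\eps,R}(E_0^2+Z'(T))$.
Choose first $\eps$, then $R$, then $\delta$.
\end{proof}

\section{Conditional stability analysis}\label{s:cond}

We take $\delta_0$ so small that $\dist(u)\le\delta_0$ implies
$\|v\|_{H^s}\le\delta$. Proposition \ref{p:key} applies at every time up to $T$,
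so by \eqref{key2},
\begin{equation}\label{mono}
e^{-t/C_*}\big(Z(t)-C_*E_0^2\big)\quad\text{is nondecreasing on }[0,T].
\end{equation}

\subsection{Proof of nonlinear stability}

\begin{proof}[Proof of Theorem \ref{t:main}(i)]
Let $u$ be trapped. If $Z(t_0)>C_*E_0^2$ for some $t_0$, then $Z$ grows
exponentially by \eqref{mono}, which is impossible because $Z'\le\delta^2$.
Thus $Z\le C_*E_0^2$ for all time, and \eqref{bound} follows from \eqref{key1}
and \eqref{basic}.

In particular, $X$ and $J$ are finite for $T=\infty$. Choose $t_m\to\infty$
with $\|v_x(t_m)\|_{H^{s-1}}\to0$; then $\|z(t_m)\|_{L^\infty}\to0$.
We use \eqref{law} with
\[
\eta_\kappa(y)=\kappa\big(\sqrt{\kappa^2+y^2}-\kappa\big),\qquad\kappa>0 .
\]
This function satisfies $0\le\eta_\kappa''\le1$ and
$\eta_\kappa(y)\le\min(y^2/2,\kappa|y|)$, and $\eta_\kappa(y)\ge y^2/3$ for
$|y|\le\kappa$. Integrating over $(t_0,t_m)\times(0,\infty)$, we find
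\[
\limsup_{m\to\infty}\frac13\int_0^\infty z_j(x,t_m)^2dx
\le\int_0^\infty\eta_\kappa(z_j(x,t_0))\,dx+e(t_0).
\]
Here $e(t_0)$ is the integral over $t\ge t_0$ of the majorants \eqref{sigma} of
$|F_j(0,t)|$ and $\int_0^\infty|\sigma_j|\,dx$. It is independent of $\kappa$,
and tends to zero as $t_0\to\infty$ because $X,J<\infty$. Let $\kappa\to0$,
using dominated convergence, and then $t_0\to\infty$. Together with the same
argument on $x\le0$, this gives $\|v(t_m)\|_{H^s}\to0$. Estimate \eqref{bound},
applied with initial time $t_m$, now gives \eqref{conv}.
\end{proof}

\subsection{Control by the unstable component}

To find trapped solutions we need only a crude linear bound; compare
\cite[Proposition 2.1]{Z3}.

\begin{lemma}\label{l:semi}
For every $\gamma>0$, $\|e^{tL}w\|_{H^s}\le C_\gamma e^{\gamma t}\|w\|_{H^s}$ for
$w\in\Sigma_{cs}$ and $t\ge0$.
\end{lemma}

\begin{proof}
Fix $T$. The map $v_0\mapsto\omega e^{tL}v_0$ is compact from $H^s$ to
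$L^2((0,T)\times\R)$, by Rellich's theorem and dominated convergence. It
therefore has norm at most $1$ on a closed subspace of finite codimension.
By the linear case of \eqref{key1}, $e^{TL}$ lies within $\sqrt{2C_*}$ of an
operator of finite rank, whatever $T$ is. So $e^{t(L-\gamma)}$ is quasi-compact.
Such a semigroup decays exponentially on the spectral complement of the
finitely many eigenvalues of its generator with nonnegative real part
\cite[Theorem V.3.1]{EN}. For small $\gamma$ that complement is $\Sigma_{cs}$.
\end{proof}

\begin{proposition}\label{p:control}
Under \eqref{small}, with $\delta$ sufficiently small,
\[
\sup_{0\le t\le T}\|v(t)\|_{H^s}\le C\Big(E_0+\sup_{0\le t\le T}|\Pi_uv(t)|\Big).
\]
\end{proposition}

\begin{proof}
Let $m$ be the supremum on the right, and $Y(t)=E_0^2+Z(t)$. By \eqref{key1},
$\|v(t')\|_{H^s}^2\le C_*Y(t)$ for $t'\le t$, so it suffices to bound $Y$.
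Let $\ell>0$. For $t\le\ell$, the inequality $Y'\le C_*Y$ gives
$Y(t)\le C_\ell E_0^2$. For $t\ge\ell$, Duhamel's formula and
$e^{tL}\bar u_x=\bar u_x$ give
\[
v(t)=\Pi_1e^{\ell L}v(t-\ell)+\Pi_1\int_{t-\ell}^te^{(t-t')L}\cN(t')\,dt' .
\]
By Lemma \ref{l:semi} with $\gamma=1/(4C_*)$, (F2) and \eqref{basic},
\[
Z'(t)\le\|v(t)\|^2\le Ce^{\ell/(2C_*)}Y(t-\ell)+C_\ell\big(m^2+\delta^2Y(t)\big).
\]
By \eqref{mono}, $Y(t-\ell)\le(1+C_*)E_0^2+e^{-\ell/C_*}Y(t)$. Substituting in
\eqref{key2},
\[
Y(t)\le C_\ell(E_0^2+m^2)+\big(Ce^{-\ell/(2C_*)}+C_\ell\delta^2\big)Y(t).
\]
Take $\ell$ large and then $\delta$ small.
\end{proof}

\subsection{The stable manifold}

\begin{proof}[Proof of Theorem \ref{t:main}(ii)]
Every $v(0)\in\bar u_x^\perp$ is uniquely of the form $w+\Pi_1\zeta_0$, with
$w\in\Sigma_{cs}\cap\bar u_x^\perp$ and $\zeta_0=\Pi_uv(0)$. Since
$\Pi_u\bar u_x=0$, the function $\zeta=\Pi_uv$ solves
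\begin{equation}\label{zeta}
\dot\zeta=L\zeta+\Pi_u\cN .
\end{equation}
We show that for each small $w$, exactly one $\zeta_0$ gives a trapped solution.

\emph{Existence.} If $p=0$, this follows from Proposition \ref{p:control} and
continuation. If $w=0$, take $\zeta_0=0$. Otherwise we use Wa\.zewski's
retraction argument. Give $\Sigma_u$ an inner product with
$(L\zeta,\zeta)\ge c|\zeta|^2$. Let $r=K\|w\|_{H^s}^2$, where $K$ is large and
$w$ is so small that $r\le\|w\|_{H^s}$, and let $|\zeta_0|\le r$. As long as
$|\zeta|\le r$, Proposition \ref{p:control} and (F1) show that the solution
exists with $\|v\|_{H^s}\le C\|w\|_{H^s}<\delta_0$. At the first time that
$|\zeta|=r$, \eqref{zeta} and \eqref{basic} give
\[
\frac{d}{dt}|\zeta|\ge(cK-C)\|w\|_{H^s}^2>0 .
\]
If this time were finite for every $\zeta_0$, it would be continuous in
$\zeta_0$ by this transversality and (F1). The value of $\zeta$ at that time
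would then be a retraction of the ball $|\zeta_0|\le r$ onto its boundary,
which is impossible. So some $\zeta_0=:\Phi(w)$ with $|\zeta_0|\le r$ gives a
trapped solution.

\emph{Uniqueness and Lipschitz continuity.} As in \cite{Z3}, we combine damping
with a time weight. Let $v,v^*$ be trapped, and put $d=v-v^*$,
$\beta=\dot\alpha-\dot\alpha^*$, $F=\cN-\cN^*$. Fix $\gamma>0$ smaller than the
real parts of all unstable eigenvalues, and write
$|d|_k=\|e^{-\gamma t}d\|_{L^2(0,\infty;H^k)}$, which is finite for $k\le s$.
On $\lambda=\gamma+i\tau$ the Laplace transforms satisfy
\[
(\lambda-L)\hat d=d(0)+\hat F+\hat\beta\bar u_x .
\]
For $|\tau|\le\tau_0$ we use $\hat d=\Pi_1(\lambda-L)^{-1}(d(0)+\hat F)$ and
(F2). For $|\tau|\ge\tau_0$ we use
$\hat d=\lambda^{-1}(L\hat d+d(0)+\hat F+\hat\beta\bar u_x)$.
By Plancherel's theorem and \eqref{basicdiff},
\[
|d|_0\le(C/\tau_0+C_{\tau_0}\delta)|d|_2+C_{\tau_0}\|d(0)\| .
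\]
With $\tau_0$ large and $\delta$ small, \eqref{dampdiff} gives
$|d|_2\le C\|d(0)\|_{H^2}$. Since $\Pi_ud$ is bounded, \eqref{zeta} implies
\[
|\zeta_0-\zeta_0^*|=\Big|\int_0^\infty e^{-tL}\Pi_uF\,dt\Big|
\le C\delta|d|_2\le C\delta\big(\|w-w^*\|_{H^2}+|\zeta_0-\zeta_0^*|\big).
\]
Hence $|\zeta_0-\zeta_0^*|\le C\delta\|w-w^*\|_{H^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(iii)]
Let $\cM'$ be a center stable manifold. By \eqref{bound}, it contains every
point of $\cM$ close enough to $\cT$. Conversely, let $u_0\in\cM'$. As long as
$v$ stays small, $\bar u+v(t)\in\cM'$, and so $|\Pi_uv|=o(\|v\|_{H^s})$.
The last term in Proposition \ref{p:control} can then be absorbed, giving
$\|v\|_{H^s}\le CE_0$. For small $E_0$ this persists for all time by
continuation, so $u_0\in\cM$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:semi}]
Theorem \ref{t:main} applies with $s=3$, by Lemma \ref{l:evans}. The unshifted
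perturbation solves $v_t-v_{xx}=-(f(\bar u+v)-f(\bar u))_x$ with $f\in C^4$.
By standard parabolic smoothing, data of small size $E$ in $H^2$, or in
$L^2\cap L^\infty$, give a solution of size at most $CE$ in the same norm on
$[0,1]$, and of size at most $CE$ in $H^3$ at $t=1$. If $u_0$ lies on the
manifold of \cite{Z1}, so does $u(1)$, and $u(1)\in\cM$ by (iii). If $p=0$, then
$u(1)\in\cM$ by (ii). In both cases (i) applies from $t=1$ on. Finally, a solution on one $H^2$ center
stable manifold stays within $CE$ of $\cT$, and so belongs to any other.
\end{proof}

\section{Instability for $q>2$}\label{s:sharp}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Choose an integer $m\ge2$ and an exponent $\sigma$ with $2/q<\sigma<1-1/m$.
Consider, for $u=(U,\rho,w_1,\dots,w_m)$, the system
\begin{align*}
U_t+(U^2/2)_x&=U_{xx},\qquad\qquad \rho_t+2\rho_x=\rho_{xx},\\
\partial_tw_j+(2+1/j)\partial_xw_j+\partial_x(\rho w_{j-1})&=\partial_x^2w_j,
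\qquad 1\le j\le m,\quad w_0:=0,
\end{align*}
with profile $\bar u=(-\tanh(x/2),0,\dots,0)$. The characteristic speeds at
$u_\pm$ are $\mp1$, $2$ and $2+1/j$, so this is a Lax $1$-shock with simple
nonzero speeds. It is transversal because $u_-$ is a source of the profile
equation. The jump and the outgoing eigenvectors lie along the $m+2$ coordinate
axes, so the Liu--Majda determinant is nonzero. The operator $L$ is diagonal.
Its first entry is the linearization about the Burgers shock, whose only
eigenvalue in $\Re\lambda\ge0$ is $0$ \cite{Sat}, and the others have constant
coefficients. Thus (D1) holds and $p=0$.

We leave $U$ unperturbed. The other equations are linear when solved in order,
so solutions are global. Let $k\to0^+$ and $\epsilon=k^\sigma$.

\emph{Periodic data.} Take $\rho=w_1=2\epsilon\cos kx$ and $w_2=\dots=w_m=0$ at
$t=0$. With $y=x-2t$ we have $\rho=2\epsilon e^{-k^2t}\cos ky$, and $w_j$ is a
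trigonometric polynomial in $ky$ of degree at most $j$. The coefficient $c_j(t)$
of $e^{ijky}$ in $w_j$ satisfies $c_1=\epsilon e^{-ikt-k^2t}$ and
\[
\dot c_j+(ik+j^2k^2)c_j=-ijk\epsilon e^{-k^2t}c_{j-1},\qquad c_j(0)=0\qquad(j\ge2).
\]
Hence $c_j=\epsilon(-i\epsilon/k)^{j-1}e^{-ikt}d_j(k^2t)$, where $d_1(\tau)=e^{-\tau}$ and
\[
d_j'+j^2d_j=je^{-\tau}d_{j-1},\qquad d_j(0)=0 .
\]
The $d_j$ are independent of $k$ and positive for $\tau>0$. At $t=k^{-2}$,
the maximum of $|w_m|$ over a period is therefore at least
\begin{equation}\label{growth}
|c_m(k^{-2})|=d_m(1)\,k^{m\sigma+1-m}\to\infty .
\end{equation}

\emph{Localization.} Multiply these data by $\psi(k^2x)$, where
$\psi\in C_c^\infty$, $0\le\psi\le1$, and $\psi=1$ on $[-7,7]$. The new data
have norm $O(k^{\sigma-2/q})\to0$ in $W^{r,q}\cap W^{r,\infty}$.
For both the periodic and the localized solution, Duhamel's formula gives
$|\rho|\le2$ and $|w_j|\le C(1+t)^{(j-1)/2}$.

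Let $\|\phi\|_*=\sup_xe^{-|x|}|\phi(x)|$. For $|a|\le3$, the explicit kernel of
$S_t=e^{t(\partial_x^2-a\partial_x)}$ gives
\[
\|S_t\phi\|_*\le Ce^{5t}\|\phi\|_*,\qquad
\|\partial_xS_t\phi\|_*\le Ct^{-1/2}e^{5t}\|\phi\|_* .
\]
Let $\Delta$ denote the difference of the two solutions. The data differ by at
most $2e^{-7/k^2}$ in this norm, so
$\|\Delta\rho\|_*+\|\Delta w_1\|_*\le Ce^{5t-7/k^2}$. By Duhamel's formula and
induction on $j$,
\[
\|\Delta w_j(t)\|_*\le C(1+t)^{(j-1)/2}e^{5t-7/k^2}.
\]
At $t=k^{-2}$ we obtain $|\Delta w_m|\le Ck^{1-m}e^{-1/k^2}\to0$ on
$|x|\le k^{-2}$, an interval containing a full period. By \eqref{growth},
$\|w_m(k^{-2})\|_{L^\infty}\to\infty$ for the localized solution. Since the
$w_m$ component of every translate of $\bar u$ is zero, the theorem follows.
\end{proof}

\appendix
\section{Proofs of auxiliary lemmas}\label{s:app}

\begin{proof}[Proof of Lemma \ref{l:damp}]
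Following \cite{MaZ2,Z4}, we combine a weight of Goodman's type \cite{Go} with
Kawashima's compensator \cite{Ka,SK}. Put
\[
y=q_x,\qquad Y=\|y\|+\|y_{2,x}\|,\qquad
\cR=(\delta Y+\|y_2\|+\|\Lambda\|)(Y+\|\Lambda\|).
\]
Note that $|W_t|\le C\delta$, that $|W_x|+|W-W(u_\pm)|\le C(\omega+\delta)$ on
$\pm x\ge0$, and that $\|q_t\|\le C(Y+\|\Lambda\|)$. We have
\begin{align*}
y_{1,t}&=-(\tilde A_{11}-\dot\alpha)y_{1,x}-\tilde A_{12}y_{2,x}
+O\big((\omega+\delta)|y|+\Lambda\big),\\
y_{2,t}&=\partial_x\big(by_{2,x}-\tilde A_{21}y_1-(\tilde A_{22}-\dot\alpha)y_2+r_2\big).
\end{align*}
Let $\kappa(x)$ solve $\kappa'=\pm\Gamma\omega\kappa$ with $\inf\kappa=1$, the
sign being opposite to that of $S_1\tilde A_{11}$. It is bounded, since
$\omega$ is integrable. Take the inner product of the equations with
$\kappa Sy$ and integrate by parts. The transport term in the first equation gives
$\frac12\int(\kappa S_1(\tilde A_{11}-\dot\alpha))_xy_1\cdot y_1$. The coupling
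terms give $\int\kappa\,y_{2,x}\cdot(S_2\tilde A_{21}-(S_1\tilde A_{12})^T)y_1$,
where the matrix is $O(\omega+\delta)$ by (H3). Thus
\[
\frac{d}{dt}\frac12\int\kappa Sy\cdot y
+c\int\kappa\big(|y_{2,x}|^2+\Gamma\omega|y_1|^2\big)
\le C\int\kappa\omega|y_1|\big(|y_1|+|y_{2,x}|\big)+C_\Gamma\cR .
\]
Fix $\Gamma$ so large that the integral on the right can be absorbed on the left.

Let $(m_{ij})$ be the matrix of the form $|y_2|^2$ in an eigenbasis of
$\tilde A_\pm=\tilde A(W(u_\pm))$, with eigenvalues $a_j$. Then $m_{jj}>0$, since
an eigenvector in the kernel of $\tilde B$ would violate (H2). The skew form
with entries $2m_{ij}/(a_i-a_j)$, $i\ne j$, in this basis defines a
skew-symmetric matrix $K_\pm$ with
$y\cdot K_\pm\tilde A_\pm y\ge c|y|^2-|y_2|^2$. Let $K(x)$ be smooth,
skew-symmetric and equal to $K_\pm$ on $\pm x\ge1$. Then
\begin{align*}
\frac{d}{dt}\frac12\int y\cdot Kq&=\int y\cdot Kq_t-\frac12\int q_t\cdot K'q\\
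&\le-c\|y\|^2+C\Big(\|y_{2,x}\|^2+\int\omega|y_1|^2\Big)+C\cR .
\end{align*}
Also $\frac{d}{dt}\|q\|^2\le C\cR$. For a small fixed $\eps>0$, the functional
\[
\cE=\frac12\int\kappa Sy\cdot y+\frac\eps2\int y\cdot Kq+\|q\|^2
\]
is therefore equivalent to $\|q\|_{H^1}^2$ and satisfies $\dot\cE+cY^2\le C\cR$.
Since $\|y_2\|^2\le\|q\|\|y_{2,x}\|\le\|\Lambda\|Y$, Young's inequality
completes the proof for small $\delta$.
\end{proof}

\begin{lemma}\label{l:evans}
Condition (D2) holds in each of the following cases.

(a) $\bar u$ is a transversal Lax profile, and $u_+-u_-$ together with the
outgoing eigenvectors of $A_+$ and $A_-$ forms a basis of $\R^n$.

(b) The Evans function $\mathcal D(\lambda)$ has a simple zero at $\lambda=0$.
\end{lemma}

\begin{proof}
Let $(w,\beta)$ be as in (D2).

(a) Integration gives $A_+w_+-A_-w_-=\beta(u_+-u_-)$. Since $w_\pm$ are
outgoing, $w_\pm=0$ and $\beta=0$. Then $w$ is a decaying solution of the
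linearized profile equation $B(\bar u)w_x=Aw$. For a transversal Lax connection
such solutions are multiples of $\bar u_x$.

(b) We recall the construction in \cite{ZH,MaZ1}. The function $\mathcal D$ is
the Wronskian at $x=0$ of analytic families of solutions $\phi_j^\pm$ of
$L\phi=\lambda\phi$ on $\pm x\ge0$. At $\lambda=0$ these form bases of the
solutions with outgoing, possibly zero, limit at $\pm\infty$. One may take
$\phi_1^\pm$ among the fast decaying modes, with $\phi_1^\pm=\bar u_x$ at
$\lambda=0$. Then $y^\pm=\partial_\lambda\phi_1^\pm|_{\lambda=0}$ decay at
$\pm\infty$ and solve $Ly^\pm=\bar u_x$. The condition $\mathcal D'(0)\ne0$
says that $y^+-y^-$, $\bar u_x$ and the $\phi_j^\pm$, $j\ge2$, have independent
Cauchy data at $x=0$. Now $w+\beta y^\pm=\sum_jc_j^\pm\phi_j^\pm$ on
$\pm x\ge0$. Subtracting the Cauchy data gives $\beta=0$ and $c_j^\pm=0$ for
$j\ge2$, so $w$ is a multiple of $\bar u_x$.
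\end{proof}

\end{document}
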